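# Almost Lipschitz stability for the recovery of a spacetime from nonlinear waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kurylev, Lassas and Uhlmann proved that measurements of nonlinear waves near one observer determine the conformal structure of a causal diamond. We prove that this determination is Hölder stable with every exponent below 1. The result holds in all dimensions $d\ge3$, needs no assumption on conjugate points, trapping or topology, and also recovers the potential and the nonlinearity up to gauge. The exponent 1 cannot be reached, and without the nonlinearity no Hölder estimate holds.

## 1. Introduction

We study the equation
$$(\Box_g+V)u+qu^2=f,\qquad \Box_g=-\operatorname{div}_g\operatorname{grad}_g. \tag{1}$$
The source $f$ is placed, and $u$ is observed, near a timelike curve.

### Previous results

Kurylev, Lassas and Uhlmann [14] showed that in dimension four these data determine the conformal class of $g$ in a causal diamond. Their theorem was extended to other nonlinearities [17], and to other dimensions and disjoint sources and receivers [7]. These are uniqueness theorems. To my knowledge, no rate of stability for the metric was known. The closest results are the following.

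* **Nonlinear equations with known metric.** The coefficient of $u^m$, $m\ge4$, is Hölder stable from boundary data [16]. The potential in the cubic equation on Minkowski space is stable from local data [6].
* **Linear time-independent equations.** For general Riemannian manifolds the best estimates are double logarithmic [2, 3]. Hölder estimates are known under geometric restrictions, for example for generic simple metrics with full boundary data [21]. Exponential instability occurs behind an obstacle [4].
* **Linear time-dependent equations.** Even uniqueness is open in general. It holds near the Minkowski metric [20]. For a known metric with a null-cone foliation, the potential is Lipschitz stable [10].

### Results

Let $M_1,M_2$ be closed connected manifolds of dimension $n\ge2$, not assumed diffeomorphic. Put $X_j=\mathbb R\times M_j$ and $d=n+1$. A smooth real triple $\mathbf a=(g,V,q)$ on $X_j$ is *admissible* if $g$ is Lorentzian, $dt$ is timelike and $q$ vanishes nowhere. Then $g$ is globally hyperbolic. Compactness of $M_j$ is only a convenience, because of finite speed of propagation.

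As a priori information we fix sets $\mathcal A_j$ of admissible triples that are compact in the $C^\infty$ topology.

An open subset of $X_1$ is identified with an open subset of $X_2$. Let $\Omega$ be open and relatively compact in it. Let $\mu:[-1,1]\to\Omega$ be a smooth curve that is future timelike for all metrics in $\mathcal A_1$ and $\mathcal A_2$.

Fix an integer $s>d/2$ and a small $\varepsilon_0>0$. For real $f\in C_c^\infty(\Omega)$ with $\|f\|_{H^s}\le\varepsilon_0$, equation (1) has a unique solution vanishing in the past, on a fixed time slab containing $\overline\Omega$. Set $S_{\mathbf a}f=u|_\Omega$. We assume that
$$\|S_{\mathbf a_1}f-S_{\mathbf a_2}f\|_{L^2(\Omega)}\le\delta\quad\text{for all such }f. \tag{2}$$

For a positive function $\lambda$, the substitution $u=\lambda\tilde u$ transforms $\mathbf a$ into
$$\mathbf a^\lambda=\Big(\lambda^{\frac4{d-2}}g,\ \ \lambda^{-\frac{d+2}{d-2}}(\Box_g+V)\lambda,\ \ \lambda^{\frac{d-6}{d-2}}q\Big).$$
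This does not change measurements made where $\lambda=1$.

**Theorem 1.** For every $k\in\mathbb N$ and $\theta\in(0,1)$ there are $C,\delta_0>0$ with the following property. Suppose $\mathbf a_j\in\mathcal A_j$ satisfy (2) with $0<\delta\le\delta_0$. Let
$$K=J^+_{g_1}(\mu(-1))\cap J^-_{g_1}(\mu(1)).$$
Then on a neighbourhood of $K$ there are a smooth embedding $\Phi$ into $X_2$ and a smooth $\lambda>0$, with $\Phi=\mathrm{id}$ and $\lambda=1$ near $\mu$, such that
$$\big\|(\Phi^*\mathbf a_2)^\lambda-\mathbf a_1\big\|_{C^k(K)}\le\delta^\theta,\qquad \|\log\lambda\|_{C^k(K)}\le C.$$

Norms are taken with respect to fixed Riemannian metrics. If $q_1=q_2=1$ and $d\ne6$, it follows that $\lambda=1+O(\delta^\theta)$, so the metric itself is recovered.

For time-independent coefficients we obtain a nonlinear counterpart of Gel'fand's problem.

**Corollary 2.** Suppose all triples are independent of $t$, with $g=-dt^2+\bar g$. Let $\Omega=(0,T)\times O$, where $O$ is a common open subset of $M_1$ and $M_2$. Suppose $p\in O$ satisfies $T>2\max\operatorname{dist}_{\bar g_1}(p,\cdot)$ throughout $\mathcal A_1$. For all $k$ and $\theta\in(0,1)$ and all sufficiently small $\delta>0$, (2) implies that there is a diffeomorphism $\phi:M_1\to M_2$, equal to the identity near $p$, with
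$$\|\phi^*(\bar g_2,V_2,q_2)-(\bar g_1,V_1,q_1)\|_{C^k(M_1)}\le\delta^\theta .$$

**Proposition 3.** (i) For large $k$, the bound $\delta^\theta$ in Corollary 2 cannot be replaced by $C\delta$.

(ii) If $q_1=q_2=0$, Corollary 2 fails for every $\theta>0$ and $k\ge1$, even on a fixed flat torus.

The constants in Theorem 1 and Corollary 2 come from compactness and are not effective.

### Method

The main tool is the Gaussian beam interaction calculus of Lassas, Liimatainen, Pohjola and Tyni [15], which has an elliptic precursor in [8]. The sum of two non-parallel null covectors is not null, so the wave generated by a product of two beams has an explicit expansion to all orders. In [15] this gives uniqueness for coefficients and sources when the metric is known.

We use the calculus in two new ways. It works at *every* crossing of two rays, so it applies in an unknown geometry (Section 4). It also works to *every order*, so we can extrapolate in the frequency and measure the distance between rays with an arbitrarily small loss (Section 5).

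We also borrow higher order linearization and earliest observation sets from [14], three-wave configurations from [5, 7], and the use of subprincipal amplitudes from [9].

## 2. Reductions

Suppose Theorem 1 fails. Then there are $\mathbf a_j^\nu\in\mathcal A_j$ satisfying (2) with $\delta_\nu\to0$, for which the conclusion fails with $C=\nu$. Passing to a subsequence, we assume $\mathbf a_j^\nu\to\mathbf a_j$.

Write $Y_\nu=O^*$ if, for every $\theta<1$, we have $|Y_\nu|\le\delta_\nu^\theta$ for all large $\nu$. We use three elementary facts.

**(A)** If functions are bounded in $C^\infty$ and are $O^*$ in $L^2_{\rm loc}$, then they are $O^*$ in $C^\infty$, that is, locally uniformly with all derivatives. This follows by interpolation, and also holds on closed intervals.

**(B)** To prove that $Y_\nu=O^*$ locally uniformly, it suffices to prove that $Y_\nu(x_\nu)=O^*$ whenever $x_\nu$ converges along a subsequence. All statements below apply to subsequences.

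**(C)** If $\sum_{m=-1}^Nc_mh^m$, with values in a normed space, is bounded by $\eta$ on $[h_0,2h_0]$, then $|c_m|\le C_N\eta h_0^{-m}$.

### The four-linear form

Let $P=\Box_g+V$, with retarded and advanced inverses $G$ and $G^*$. Energy estimates give $G:H^m\to H^{m+1}$ on functions on the slab that vanish near its initial time. Hence $u=Gf-G(qu^2)$ is solved by contraction in the algebra $H^s$. The solution is analytic in $f$, uniformly in $\mathcal A_j$. Its first Taylor terms are
$$u_1=Gf,\qquad u_2=-G(qu_1^2),\qquad u_3=2G\big(qu_1G(qu_1^2)\big).$$
The identity $G-G'=G(P'-P)G'$ shows that these depend on the coefficients in a Lipschitz way, when the latter are measured in a sufficiently high $C^m$ norm.

Apply (2) to $hf$, expand to order $N$ in $h$, and use (C) with $h_0=\delta_\nu^{1/N}$. Since $N$ is arbitrary, each of $u_1,u_2,u_3$ differs for the two triples by $O^*$ in $L^2(\Omega)$, uniformly for $f$ bounded in $H^s$.

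Take $f=P_1^\nu w$ with $w\in C_c^\infty(\Omega)$. In $\Omega$ we have
$$(P_1^\nu-P_2^\nu)w=P_2^\nu(G_2^\nu-G_1^\nu)f .$$
Choosing $w$ locally polynomial and using (A), we see that the metrics and potentials differ by $O^*$ in $C^\infty(\Omega)$. Applying $P_2^\nu$ to the difference of the terms $u_2$ gives the same for $q$. In particular $\mathbf a_1=\mathbf a_2$ in $\Omega$.

With $v_0=G^*f_0$ and $v_i=Gf_i$ for $i=1,2,3$, define
$$\mathcal T(f_0,\dots,f_3)=\sum_{ijk=123,\,213,\,312}\int q\,v_0v_i\,G(qv_jv_k)\,dV_g .$$
Then $\mathcal T(f_0,f,f,f)=\frac32\int f_0u_3\,dV_g$. By polarization, for complex sources supported in a fixed compact subset of $\Omega$,
$$|(\mathcal T_1^\nu-\mathcal T_2^\nu)(f_0,\dots,f_3)|\le\delta_\nu'\prod_i\|f_i\|_{H^s},\qquad \delta'_\nu=O^*. \tag{3}$$
In the limit, $\mathcal T_1=\mathcal T_2$.

### A tube around the observer

Choose a coordinate tube $U=(-2,2)\times\mathbb B\Subset\Omega$, with $\mathbb B$ a ball, such that:

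* $\mu$ lies in $[-1,1]\times\{0\}$;
* the vertical lines are future timelike;
* the horizontal discs, including the top and bottom, are spacelike and acausal in both limit spacetimes.

To achieve the last property, take small discs in the time slices of $X_1$. A causal curve in $X_2$ between two nearby points is short. It therefore stays in $\Omega$, where the time function of $X_1$ is strictly monotone along it.

Fix a smaller tube $U'\Subset U$ of the same kind containing $\mu$. Using a cutoff, change $\mathbf a_2^\nu$ by $O^*$ so that
$$\mathbf a_1^\nu=\mathbf a_2^\nu\quad\text{near }\overline U.$$
This preserves (3) and does not affect the estimates we seek.

## 3. The interaction of four beams

A null covector $\rho$ at $z\in U$ determines a geodesic $\gamma$ with $\dot\gamma=\rho^\sharp$ at $z$. It carries the covector $\xi=\dot\gamma^\flat$. Its *forward ray* and *backward ray* are its parts in $J^+(z)$ and $J^-(z)$, whatever the sign of $\rho$.

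We have
$$P(e^{i\varphi/h}A)=e^{i\varphi/h}\big(h^{-2}\langle d\varphi,d\varphi\rangle A-ih^{-1}\mathcal L_\varphi A+PA\big), \tag{4}$$
where $\mathcal L_\varphi A=2\langle d\varphi,dA\rangle-(\Box_g\varphi)A$.

The standard Gaussian beam construction ([12, §2.4], [9, §4]) gives smooth $\varphi$ and $A\sim\sum h^mA_m$ near $\gamma$ with the following properties. On $\gamma$ we have $\varphi=0$ and $d\varphi=\xi$. Also $\operatorname{Im}\varphi\ge c\operatorname{dist}(\cdot,\gamma)^2$, and
$$\langle d\varphi,d\varphi\rangle=0,\qquad \mathcal L_\varphi A_0=0,\qquad \mathcal L_\varphi A_m=-iPA_{m-1} \tag{5}$$
hold to infinite order on $\gamma$. The Taylor coefficients solve ordinary differential equations along $\gamma$, with data prescribed on the horizontal disc through $z$. They are summed by Borel's lemma, with uniform bounds in compact families.

Let $x'$ be coordinates on that disc, centred at $z$. We prescribe $\varphi=\rho\cdot x'+i|x'|^2$ there. The beam is *plain* if $A=1$ on the disc, and *odd* if $A$ is one of the $n$ coordinates $x'$.

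For a plain beam, $A_0\ne0$ on $\gamma$. For an odd beam, $A_0=\ell A_0^{\rm plain}$, where $\ell=0$ on $\gamma$ and $\langle d\varphi,d\ell\rangle$ vanishes to infinite order there. Differentiating this last relation gives a linear homogeneous differential equation for $d\ell$ along $\gamma$. Consequently,
$$\text{the $n$ covectors $d\ell$ form a basis of the complex annihilator of $\dot\gamma$}, \tag{6}$$
uniformly in compact families.

For a forward ray, cut $A$ off to a thin neighbourhood of $\gamma$. Let $\chi$ switch from 0 to 1 along $\gamma$ just after $z$, inside $U$. Put $f=[P,\chi](e^{i\varphi/h}A)$. Energy estimates give
$$Gf=\chi e^{i\varphi/h}A+O(h^\infty),\qquad \|f\|_{H^s}=O(h^{-s-1}).$$
Backward rays are treated in the same way with $G^*$. From now on $\chi$ is absorbed into $A$.

For two triples that agree in $U$, the Taylor series agree along the initial part of the ray. So **the two sources agree up to $O(h^\infty)$**.

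A *quadruple* consists of a backward ray $\gamma_0$ and three forward rays $\gamma_1,\gamma_2,\gamma_3$, with their covectors. The three forward rays must lie on distinct geodesics. We write $\mathcal T(h)$ for the form evaluated on the corresponding sources.

**Lemma 4.** Let $\psi=\sum_{i=0}^3\varphi_i$. Then
$$\mathcal T(h)=h^2\int e^{i\psi/h}\,b\,dV_g+O(h^\infty),\qquad b\sim\sum h^mb_m,$$
where $b$ is supported in an arbitrarily small neighbourhood of the common points of the four rays. In particular, $\mathcal T(h)=O(h^\infty)$ if there is no common point.

Put $p_{jk}=\langle d\varphi_j+d\varphi_k,d\varphi_j+d\varphi_k\rangle$. Near a common point,
$$b_0=q^2\Big(\frac1{p_{12}}+\frac1{p_{13}}+\frac1{p_{23}}\Big)\prod_iA_{i,0}.$$
For plain beams, where the cutoffs equal 1, the difference $b_1-b_0\sum_iA_{i,1}/A_{i,0}$ is a local expression in $g$, $q$, the phases and the $A_{i,0}$.

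The estimates are uniform along convergent sequences of triples and quadruples.

*Proof.* We follow [15]. Let $1\le j<k\le3$. The two geodesics meet at finitely many points of the slab, and $v_jv_k=O(h^\infty)$ outside any neighbourhood of these points. At each of them $p_{jk}=2\langle\xi_j,\xi_k\rangle\ne0$.

Let $\chi_0$ be a cutoff equal to 1 near these points and supported where $p_{jk}\ne0$. Starting from $B_{-1}=B_{-2}=0$, define
$$p_{jk}B_m=\chi_0q\,(A_jA_k)_m+i\mathcal L_{\varphi_j+\varphi_k}B_{m-1}-PB_{m-2},$$
where $(A_jA_k)_m$ is the coefficient of $h^m$ in the product of the two amplitudes. The $B_m$ vanish near the initial time. By (4) and energy estimates,
$$G(qv_jv_k)\sim h^2e^{i(\varphi_j+\varphi_k)/h}\sum_mh^mB_m .$$
Insert this into $\mathcal T$. Away from the common points, $\operatorname{Im}\psi\ge c>0$ on the support of the integrand. The formulas follow from the cases $m=0,1$ of the recursion. The same cutoffs work for all nearby triples and quadruples, which gives uniformity. ∎

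We use stationary phase in the following form [11, Theorem 7.7.5]. Suppose $\tilde\psi(0)=0$, $d\tilde\psi(0)=0$ and $H=\tilde\psi''(0)$ has positive definite imaginary part. For $u$ supported near 0,
$$\int e^{i\tilde\psi/h}u\,dw\sim\kappa h^{d/2}\sum_mh^m(L_mu)(0),\qquad \kappa=\det(H/2\pi i)^{-1/2}. \tag{7}$$
The $L_m$ are differential operators, $L_0=1$, and $L_1=\frac i2\sum(H^{-1})_{jk}\partial_j\partial_k$ plus terms of lower order. The expansion is uniform for bounded families with $\operatorname{Im}H\ge c$.

A quadruple is *resonant at $x$* if:

* $x$ is the only common point of its rays and is not an initial point;
* the covectors $\xi_i$ at $x$ are pairwise non-parallel and sum to zero.

In this case we choose the cutoffs to equal 1 near $x$.

**Lemma 5.** For a resonant quadruple, $h^{-2-d/2}\mathcal T(h)\sim\sum_{m\ge0}c_mh^m$. We have $c_0\ne0$ if all beams are plain, and $c_0=0$ if one is odd.

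*Proof.* At $x$ we have $\psi=0$, $d\psi=0$ and $\operatorname{Im}\psi''>0$. So (7) applies, and $c_0$ is a nonzero multiple of $b_0(x)$. The numbers $p_{jk}(x)$ are real and nonzero, with sum $\langle\xi_0,\xi_0\rangle=0$. Hence
$$\frac1{p_{12}}+\frac1{p_{13}}+\frac1{p_{23}}=-\frac{p_{12}^2+p_{13}^2+p_{23}^2}{2p_{12}p_{13}p_{23}}\ne0.\qquad∎$$

**Completion.** Three distinct null directions span a Lorentzian 3-space, whose null directions form a circle. Choose a fourth direction on this circle, as close as we like to one of the three. Any three of the four are linearly independent, so the four directions carry nonzero covectors with sum zero. This can be done continuously in the metric and the given directions.

## 4. The limit spacetimes

This section concerns the limit metrics. We need a precise form of the uniqueness theorem, and we prove it directly.

Let $D_j=I^+(U)\cap I^-(U)\subset X_j$. This set is open, connected and causally convex, and it contains $U$.

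We use two standard facts.

* A causal curve with a corner has chronologically related endpoints [19, Proposition 10.46].
* In a globally hyperbolic spacetime, the null cut function is lower semicontinuous [1, Proposition 9.33].

An *outgoing leg* at $x\in D_j$ is a future null geodesic segment from $x$ to an *endpoint* $z\in U\setminus\{x\}$ that remains achronal when prolonged slightly beyond $z$. *Incoming legs* are defined by time reversal.

An outgoing leg lies on a backward ray from $z$, and an incoming leg lies on a forward ray. The *copy* of a leg is the ray with the same initial data in the other spacetime.

**Lemma 6.** Let $x\in D_j$. The following statements and their time reversals hold.

(a) Outgoing legs at $x$ exist and lie in $D_j$. Null segments close to a leg are legs, and so are subsegments with the same endpoint.

(b) A leg at $x$ meets any other null geodesic through $x$ only at $x$.

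(c) Let $y$ be a point of either spacetime. If $J^+(y)$ contains the endpoints of all outgoing legs at $x$, then $I^+(x)\cap U\subset I^+(y)\cap U$.

(d) The set $I^+(x)\cap U$ determines $x$ within $D_j$.

*Proof.* The set $I^+(x)\cap U$ is nonempty. Take $w$ in it. The bottom disc is acausal and $x$ lies in its chronological future, so this disc misses $J^+(x)$. The vertical line through $w$ therefore first meets $J^+(x)$ at a point $z\in U\setminus I^+(x)$ strictly below $w$.

Either $z=x$, or an achronal null segment joins $x$ to $z$. In both cases $z$ is a limit of endpoints of outgoing legs. This proves existence. It also proves (c), because $J^+(y)$ is closed. The rest of (a) follows from the definitions and lower semicontinuity.

For (b), suppose there is a second intersection. Follow the other geodesic to that point, then follow the prolonged leg. This curve has a corner, contradicting achronality.

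For (d), suppose $\tilde x$ gives the same set. Near its endpoint, every outgoing leg at $x$ lies in $J^+(\tilde x)\setminus I^+(\tilde x)$. Since corners are excluded, $\tilde x$ lies on the backward ray of each such leg. Take two legs with different directions. The case $\tilde x>x$ contradicts (b). If $\tilde x<x$, go from $\tilde x$ to $x$ along one geodesic and continue along the other leg. Its endpoint then lies in $I^+(\tilde x)$, a contradiction. ∎

A *pencil* is a family of forward rays issuing from pairwise distinct points of one horizontal disc, whose initial points and directions form a nonempty $(n-1)$-dimensional topological manifold. A *subpencil* is a nonempty open subset of a pencil.

A pencil makes sense in both spacetimes. In both, its rays lie on distinct geodesics, because the disc is acausal. A *focus* in $X_j$ is a point of $D_j$ lying on all its rays. A focus does not lie on the disc. By invariance of domain, the directions of the rays at a focus form an open set of null directions.

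**Lemma 7.** Let $x$ be a focus of a pencil $F$ in one spacetime, and suppose no subpencil has a focus there earlier than $x$. Let $\sigma$ be an outgoing leg at $x$. Then some subpencil has a focus in the other spacetime that lies on the copy of $\sigma$.

*Proof.* Discard the at most two rays of $F$ that share a geodesic with $\sigma$ in the first spacetime, or with its copy in the second. Fix $\gamma_1\in F$. Let $Z$ and $Z'$ be the finite sets in which $\gamma_1$ meets the backward ray of $\sigma$, in the first and second spacetime respectively.

By Lemma 6(b), $Z$ has no point later than $x$. By hypothesis, the rays of $F$ through a point of $Z$ earlier than $x$ form a closed nowhere dense set. Take any $\gamma_2\ne\gamma_1$ outside these sets. Completion gives $\gamma_3\in F$ and covectors such that the rays of $\sigma,\gamma_1,\gamma_2,\gamma_3$ form a quadruple resonant at $x$.

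By Lemma 5, $\mathcal T(h)$ is not $O(h^\infty)$ for plain beams. Since $\mathcal T_1=\mathcal T_2$, Lemma 4 shows that $\gamma_2$ passes through a point of $Z'$ in the second spacetime.

Thus an open subset of $F$ is covered by finitely many closed sets, one for each point of $Z'$. One of them has nonempty interior. ∎

**Proposition 8.** There is a conformal diffeomorphism $\Phi_\infty:D_1\to D_2$ equal to the identity on $U$.

*Proof. Construction.* Let $\sigma$ be an incoming leg at $x\in D_1$. The nearby legs at $x$ that end on the same disc define a pencil $F$. By Lemma 6(b), no two of its rays meet before $x$. By Lemma 7, some subpencil has a focus in $X_2$.

The number of foci of a pencil is uniformly bounded. Indeed, the slab is covered by finitely many causally convex open sets, each contained in a convex normal neighbourhood. Distinct null geodesics meet at most once in each of them.

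Choose a subpencil $F'$ with the maximal number of foci in $X_2$, and let $y$ be the earliest of them. All subpencils of $F'$ have the same foci in $X_2$, so Lemma 7 applies to $F'$ both at $x$ and at $y$.

At $x$, it shows that the endpoints of all outgoing legs at $x$ lie in $J^+(y)$. At $y$, it shows that the endpoints of all outgoing legs at $y$ lie in $J^+(x)$. By Lemma 6(c),
$$I^+(x)\cap U=I^+(y)\cap U.$$
By Lemma 6(d), $y=:\Phi_\infty(x)$ depends only on $x$. By symmetry, $\Phi_\infty$ is a bijection.

*Legs go to legs.* The pencil $F$ can be chosen arbitrarily small, so the copy of $\sigma$ contains $y$. Shortening $\sigma$ slightly at its endpoint shows that $y$ is not that endpoint.

As $\sigma$ was arbitrary, Lemma 6(c) gives $I^-(x)\cap U\subset I^-(y)\cap U$, and symmetry gives equality. Hence the copy of $\sigma$, up to $y$, is an incoming leg at $y$.

*Smoothness.* Near $x_0$ choose two smooth families of incoming legs at $x$, with distinct endpoints on one disc. Their copies lie on distinct geodesics and meet at $\Phi_\infty(x)$.

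Let $y$ be a limit point of $\Phi_\infty(x)$ as $x\to x_0$. It lies on both limiting copies, and these are achronal up to $y$ because chronology is an open relation. By the corner argument, $y$ is their first intersection. The same is true of $\Phi_\infty(x_0)$. So $\Phi_\infty$ is continuous.

Where two curves cross with non-parallel tangents, the squared coordinate distance between their points has a nondegenerate minimum. The implicit function theorem now shows that $\Phi_\infty$ is smooth. By symmetry, so is its inverse.

*Conformality.* The map $\Phi_\infty$ sends each incoming leg into its copy. So $\Phi_\infty^*g_2$ vanishes on an open subset of each null cone of $g_1$. Since $d\ge3$, it is a positive multiple of $g_1$.

Finally, for $x\in U$ take two short incoming legs inside $U$. Their copies first meet at $x$, so $\Phi_\infty(x)=x$. ∎

From now on we identify $D_1$ and $D_2$ by $\Phi_\infty$ and call the result $D$. The two limit metrics are conformal in $D$. They therefore have the same legs, and the same null bicharacteristics as unparametrized curves in $T^*D$.

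## 5. Rays that meet must almost meet

Let $\sigma$ be a leg at $x$, and let $x_\nu\to x$. An *approximation of $\sigma$ at $x_\nu$* is a sequence of $g_1^\nu$-null geodesic segments $\sigma_\nu\to\sigma$ joining $x_\nu$ to points of $U$. Let $\sigma'_\nu$ be the $g_2^\nu$-ray with the same initial data in $U$. Near $x$, it converges smoothly to the geodesic of $\sigma$.

**Proposition 9.** Let $\sigma_0$ be an outgoing leg and $\sigma_1,\sigma_2$ incoming legs at $x$, with distinct directions. For any approximations at the same points $x_\nu$, there are $y_\nu\to x$ with
$$\operatorname{dist}(y_\nu,\sigma'_{i,\nu})=O^*,\qquad i=0,1,2.$$

*Proof.* **Step 1: the defect.** By completion, add an incoming leg $\sigma_3$ near $\sigma_1$, an approximation of it, and convergent covectors with sum zero at $x_\nu$. By Lemma 6(b), the limit quadruple is resonant at $x$ in both spacetimes. So Lemma 4 localizes both forms to a fixed small coordinate ball around $x$.

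We suppress $\nu$ and absorb the volume density into $b$. Let $\psi$ and $b$ be the phase and amplitude for $\mathbf a_2^\nu$. Define
$$E=\min_y\Big(|d\psi(y)|+\sum_{i=0}^3\operatorname{dist}(y,\sigma_i')\Big),$$
where $y$ ranges over the closed ball. Then $E\to0$, and a minimizer $\bar y$ tends to $x$. We must show that $E=O^*$, and we may assume $E>0$.

Write
$$\psi(\bar y+w)=\alpha+\beta\cdot w+\tilde\psi(w),\qquad \tilde\psi(w)=O(|w|^2).$$
Each phase vanishes on its ray, so $|\alpha|+|\beta|\le CE$. The Hessian $H=\tilde\psi''(0)$ satisfies $\operatorname{Im}H\ge c$. Put $\zeta=-H^{-1}\beta\in\mathbb C^d$.

**Step 2: comparison of expansions.** Let $E\le h\le1$. Then $e^{i\beta\cdot w/h}=1+i\beta\cdot w/h+O(E^2h^{-2})$ and $\int|e^{i\tilde\psi/h}|\,dw\le Ch^{d/2}$. By (7),
$$e^{-i\alpha/h}h^{-2-d/2}\mathcal T_2^\nu(h)=\sum_{m=0}^{N-1}c_m'h^m+O(h^N+E^2h^{-2}).$$
There is no term in $h^{-1}$, because $\beta\cdot w$ vanishes at $w=0$. The constant term is
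$$c_0'=\kappa\big[b_0(\bar y)+L_1(i\beta\cdot w\,b_0)(0)\big]
=\kappa\big[b_0(\bar y)+db_0(\bar y)\cdot\zeta+O(E|b_0(\bar y)|)\big]. \tag{8}$$

For $\mathbf a_1^\nu$ we have the expansion of Lemma 5, with coefficients $c_m$. Put $R=4(s+1)+2+d/2$, which does not depend on $N$. Then (3) gives
$$\Big|\sum_{m<N}c_m'h^m-\Big(1-\frac{i\alpha}h\Big)\sum_{m<N}c_mh^m\Big|\le C_N\big(\delta'h^{-R}+h^N+E^2h^{-2}\big).$$
Fix $\epsilon\in(0,1/4)$ and $N\ge2/\epsilon$. Apply (C) with $h_0=E^\epsilon$, and set
$$\eta=\delta'E^{-R\epsilon}+E^{3/2}.$$
The coefficients of $h^{-1}$ and $h^0$ give
$$\alpha c_0=O(\eta),\qquad c_0'-c_0+i\alpha c_1=O(\eta). \tag{9}$$

**Step 3: plain and odd beams.** The phases, and hence $E,\bar y,\alpha,\beta$, do not depend on the choice of amplitudes. With four plain beams, $|c_0|\ge c$, so $\alpha=O(\eta)$.

Now make the $i$-th beam odd. Then $c_0=0$, and (9) gives $c_0'=O(\eta)$. In this case $b_0=\ell\,b_0^{\rm plain}$, where $|b_0^{\rm plain}|\ge c$ near $x$ and $\ell$ vanishes on $\sigma_i'$. Let $y_i$ be the point of $\sigma_i'$ nearest to $\bar y$. Since $\bar y-y_i$ and $\zeta$ are $O(E)$, formula (8) yields
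$$d\ell(y_i)\cdot(\bar y+\zeta-y_i)=O(\eta).$$
This holds for all $n$ odd beams. Let $e_i$ be a real unit tangent to $\sigma_i'$ at $y_i$. By (6),
$$\bar y+\zeta-y_i=\tau_ie_i+O(\eta),\qquad \tau_i\in\mathbb C,\quad \tau_i=O(E). \tag{10}$$

**Step 4: conclusion.** Take imaginary parts in (10) for $i=0,1$. The vectors $e_0,e_1$ are uniformly independent, so $\operatorname{Im}\zeta=O(\eta)$.

Put $y=\bar y+\operatorname{Re}\zeta$. The real parts of (10) give $\operatorname{dist}(y,\sigma_i')=O(\eta)$ for all $i$. Moreover,
$$d\psi(y)=\beta+H\operatorname{Re}\zeta+O(E^2)=-iH\operatorname{Im}\zeta+O(E^2)=O(\eta).$$
By the definition of $E$,
$$E\le C_\epsilon\big(\delta'E^{-R\epsilon}+E^{3/2}\big).$$
Since $E\to0$, the last term can be absorbed. Thus $E^{1+R\epsilon}\le C_\epsilon\delta'$ for large $\nu$. As $\epsilon$ is arbitrary, $E=O^*$. ∎

**Lemma 10.** Given finitely many incoming legs at $x$, approximated at the same points $x_\nu$, there are $y_\nu\to x$ within distance $O^*$ of all the rays $\sigma'_\nu$. If two of the legs have different directions, $y_\nu$ is unique up to $O^*$.

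*Proof.* Uniqueness holds because the angle between two such rays near $x$ is bounded below.

For existence, choose an outgoing leg $\sigma_0$ and an incoming leg $\sigma_1$ whose directions differ from each other and from those of the given legs. Fix approximations of them at $x_\nu$. Apply Proposition 9 with each given leg as $\sigma_2$. All the resulting points are within $O^*$ of both $\sigma'_{0,\nu}$ and $\sigma'_{1,\nu}$, so they agree up to $O^*$. ∎

## 6. Recovery of the metric

For the limit metric, let
$$D'=I^+(U')\cap I^-(U'),\qquad K'=J^+(\overline{U'})\cap J^-(\overline{U'}).$$
The set $K'$ is compact in $D$. Fix an open set $W$ with $K'\subset W\Subset D$.

**Lemma 11.** For large $\nu$ there are embeddings $\Phi_\nu:W\to D$, equal to the identity near $\overline{U'}$ and converging to the identity in $C^\infty$, such that
$$\operatorname{dist}(\Phi_\nu(x_\nu),\sigma_\nu')=O^* \tag{11}$$
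for every incoming leg $\sigma$ at a point of $W$ and every approximation $\sigma_\nu$ at $x_\nu$.

*Proof.* We first work near a point of $D$. Choose two smooth families of incoming legs $\sigma_1(x),\sigma_2(x)$ with different directions. Choose approximations $\sigma_{i,\nu}(x)$ at $x$ that converge in $C^\infty$ as families.

In a chart, let $\Phi_\nu(x)$ be the point of $\sigma'_{1,\nu}(x)$ nearest to $\sigma'_{2,\nu}(x)$. By the implicit function theorem, $\Phi_\nu$ is smooth and tends to the identity in $C^\infty$. Lemma 10, applied to these two legs together with $\sigma$, gives (11).

In $U$ the identity map satisfies (11). To see this, use two short legs inside $U$, where $g_1^\nu=g_2^\nu$.

By Lemma 10 and (B), any two of these local maps differ by $O^*$ locally uniformly on their common domain. Embed $D$ in a Euclidean space. Average finitely many local maps with a fixed partition of unity, using only the identity near $\overline{U'}$, and project back to $D$.

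The resulting maps satisfy (11) and converge to the identity on a neighbourhood of $\overline W$. Hence they are embeddings for large $\nu$. ∎

Let $\sigma_\nu(\tau)$, $0\le\tau\le\tau_0$, be a short piece of an approximation of an incoming leg, starting at $x_\nu$. Subsegments of legs are legs, so (11) and (B) show that $\Phi_\nu(\sigma_\nu(\tau))$ is within $O^*$ of $\sigma_\nu'$, uniformly in $\tau$.

Let $\sigma_\nu'(r_\nu(\tau))$ be the nearest point. The functions $r_\nu$ are bounded in $C^\infty$. By (A), the difference $\Phi_\nu\circ\sigma_\nu-\sigma'_\nu\circ r_\nu$ is $O^*$ in $C^1$. Since $\sigma_\nu'$ is null,
$$(\Phi_\nu^*g_2^\nu)\big(\dot\sigma_\nu(0),\dot\sigma_\nu(0)\big)=O^*. \tag{12}$$

The directions of incoming legs at $x$ form a nonempty open set. We can therefore choose finitely many of them such that a quadratic form vanishing on all of them is a multiple of $g_1(x)$. Evaluation on the approximating directions is then uniformly injective on $g_1^\nu$-trace-free forms. By (12), (B) and (A), the trace-free part of $\Phi_\nu^*g_2^\nu$ is $O^*$ in $C^\infty(W)$.

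Define
$$\lambda_\nu^{4/(d-2)}=\frac d{\operatorname{tr}_{g_1^\nu}\Phi_\nu^*g_2^\nu}.$$
Then $\lambda_\nu$ converges in $C^\infty(W)$ to a positive function and equals 1 near $\overline{U'}$. We have proved that
$$\lambda_\nu^{4/(d-2)}\,\Phi_\nu^*g_2^\nu=g_1^\nu+O^*\quad\text{in }C^\infty(W). \tag{13}$$

## 7. Recovery of $q$ and $V$

Let $\chi\in C_c^\infty(W;[0,1])$ equal 1 near $K'$. On $X_1$ define
$$\mathbf a_3^\nu=(g_3^\nu,V_3^\nu,q_3^\nu)=\chi\,(\Phi_\nu^*\mathbf a_2^\nu)^{\lambda_\nu}+(1-\chi)\,\mathbf a_1^\nu .$$
Since $D$ is connected and $q_1=q_2$ in $U$, the functions $q_3^\nu$ and $q_1^\nu$ have the same sign. For large $\nu$ the triples $\mathbf a_3^\nu$ are admissible, and they converge to an admissible triple.

Causal curves are uniformly Lipschitz graphs over $t$, and their limits are causal for the limit metric. So for large $\nu$, all causal curves of $g_2^\nu$ or $g_3^\nu$ with both ends in $U'$ lie in any prescribed neighbourhood of $K'$. By finite speed of propagation and gauge covariance, $\mathcal T_3^\nu=\mathcal T_2^\nu$ for sources in $U'$.

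By (13), replacing $g_3^\nu$ by $g_1^\nu$ changes the form by $O^*$. Hence (3) holds, for sources in $U'$, for the pair
$$(g_1^\nu,V_1^\nu,q_1^\nu),\qquad (g_1^\nu,V_3^\nu,q_3^\nu).$$
These triples agree in $U'$. They have the same rays, phases and leading amplitudes.

From now on legs end in $U'$. Take a quadruple of legs resonant at $x\in D'$, approximations whose covectors sum to zero at $x_\nu$, and plain beams. Compare the two expansions of Lemma 5 using (C), with $h_0=\delta_\nu^\epsilon$ and $N$ large. Since $\epsilon$ is arbitrary, the two values of $c_0$ differ by $O^*$, and so do the two values of $c_1$.

**The nonlinearity.** The statement about $c_0$ gives $(q_1^\nu)^2-(q_3^\nu)^2=O^*$ at $x_\nu$. The signs agree, so (B) and (A) give
$$q_1^\nu-q_3^\nu=O^*\quad\text{in }C^\infty(D'). \tag{14}$$

**The potential.** For an approximating leg with covector $\xi$ at $x_\nu$, let $\mathcal J(\xi)$ be the oriented integral of $V_1^\nu-V_3^\nu$ from its endpoint to $x_\nu$, in the parameter $\tau$ for which $\dot\gamma=\xi^\sharp$. Note that $\mathcal J(c\xi)=\mathcal J(\xi)/c$ for real $c\ne0$.

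By (5), along each ray
$$\frac d{d\tau}\frac{A_1}{A_0}=-\frac i2\Big(\frac{\Box_gA_0}{A_0}+V\Big).$$
The statement about $c_1$, together with Lemma 4, (7) and (14), therefore gives
$$\sum_{i=0}^3\mathcal J(\xi_i)=O^*. \tag{15}$$

We now isolate the outgoing term. Fix an outgoing leg and a non-parallel incoming leg. Normalize the covectors $\xi_+,\xi_-$ of their approximations by $\langle\xi_+,\xi_-\rangle=-\frac12$. Let $\omega$ be a unit covector orthogonal to both, convergent in $\nu$. Then
$$\xi(r)=\xi_-+r\omega+r^2\xi_+$$
is null. For small $r$ it defines an approximation of an incoming leg ending on a fixed disc.

Fix eight distinct small numbers $r_1,\dots,r_8$. For each three-element set $\Gamma$ of indices, the second divided difference of $\xi$ is
$$\sum_{i\in\Gamma}\frac{\xi(r_i)}{\prod_{j\in\Gamma\setminus\{i\}}(r_i-r_j)}=\xi_+ .$$
Put $\mathcal J_0=\mathcal J(\xi_+)$ and $\mathcal J_i=\mathcal J(\xi(r_i))$. Then (15) becomes
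$$\mathcal J_0-\sum_{i\in\Gamma}\mathcal J_i\prod_{j\in\Gamma\setminus\{i\}}(r_i-r_j)=O^*\quad\text{for all }\Gamma. \tag{16}$$

This linear system has fixed coefficients, and its kernel is trivial. Indeed, for a solution of the homogeneous system set
$$R_{12}(r)=\frac{\mathcal J_0-\mathcal J_1(r_1-r_2)(r_1-r)-\mathcal J_2(r_2-r_1)(r_2-r)}{(r-r_1)(r-r_2)},$$
and define $R_{34}$ in the same way. Both take the value $\mathcal J_i$ at $r_i$ for $i=5,\dots,8$. The numerator of their difference has degree at most 3, so they coincide. They have no common pole and vanish at infinity, so both are zero. This forces all $\mathcal J_i$ to vanish.

Hence (16) gives $\mathcal J_0=O^*$. By (B), this holds uniformly as $x_\nu$ slides along a short piece of the approximating outgoing leg. Differentiating along that piece with (A) gives $(V_1^\nu-V_3^\nu)(x_\nu)=O^*$. By (B) and (A) again,
$$V_1^\nu-V_3^\nu=O^*\quad\text{in }C^\infty(D'). \tag{17}$$

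**Proof of Theorem 1.** By the limit curve argument above, the diamonds $K$ of the metrics $g_1^\nu$ lie in a fixed compact subset of $D'$ for large $\nu$. There $\chi=1$, and $\log\lambda_\nu$ is bounded in $C^k$. Estimates (13), (14) and (17) give the conclusion of the theorem for large $\nu$. This contradicts the choice of the sequence. ∎

## 8. Proof of Corollary 2

Take $\mu=[\tau,T-\tau]\times\{p\}$, with $\tau>0$ so small that $K\supset\{T/2\}\times M_1$ throughout $\mathcal A_1$. Suppose the corollary fails, and apply the preceding construction to a sequence of counterexamples. We now regard $\Phi_\nu$ as a map into $X_2$.

The field $Y_\nu=\Phi_\nu^*\partial_t$ is Killing for $\Phi_\nu^*g_2^\nu$. By (13), $Y_\nu-\partial_t$ satisfies the conformal Killing equation of $g_1^\nu$ with an error $O^*$ in $C^\infty(D')$. It vanishes in $U'$.

For $d\ge3$ the conformal Killing equation is of finite type. Differentiating it twice expresses all third derivatives of the field linearly in terms of its 2-jet and derivatives of the error. Since $D'$ is connected, Gronwall's inequality along paths and (A) give $Y_\nu=\partial_t+O^*$ in $C^\infty(D')$.

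Comparing lengths in (13) gives $\lambda_\nu=1+O^*$. Lowering indices then gives $\Phi_\nu^*dt=dt+O^*$. Let $\phi_\nu(x)$ be the $M_2$-component of $\Phi_\nu(T/2,x)$. It follows that
$$\phi_\nu^*(\bar g_2^\nu,V_2^\nu,q_2^\nu)=(\bar g_1^\nu,V_1^\nu,q_1^\nu)+O^*\quad\text{in }C^\infty(M_1).$$

The limit $\Phi_\infty$ preserves $dt$, so it embeds the slice $\{T/2\}\times M_1$ into a slice of $X_2$. Both slices are closed and connected, so $\lim\phi_\nu$ is a diffeomorphism. Hence so is $\phi_\nu$ for large $\nu$, a contradiction. ∎

## 9. Proof of Proposition 3

Let $M_1=M_2=\mathbb R^n/\mathbb Z^n$ and $p=0$, and fix a large $T$. Choose $x_0$ lying on no geodesic loop at 0. Let $O$ be a small ball around 0. Let $\chi_0$ be a cutoff with small support that equals 1 near $x_0$.

**(i)** Take $V=0$ and $q=1$. Let $\bar g_1$ be flat, and let
$$\bar g_2=(1+e^{-L}\chi_0\sin Lx^1)\,\bar g_1,\qquad L\in\mathbb N.$$
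These metrics form a compact family together with $\bar g_1$. By Lipschitz dependence in the contraction argument of Section 2, (2) holds with $\delta=Ce^{-L}L^{m_0}$ for a fixed $m_0$.

The scalar curvature of $\bar g_2$ satisfies $\sup|\nabla^{k-2}\mathrm{Scal}|\ge ce^{-L}L^k$. This quantity is invariant under diffeomorphisms, so a Lipschitz estimate in $C^k$ would make it $O(\delta)$. That is impossible for $k>\max(m_0,1)$.

**(ii)** We use the entropy method of Mandache [18], as developed in [13].

Consider the unit speed geodesics from 0 to $x_0$ of length at most $T+3$. Their velocities at $x_0$ form a finite set $\mathcal V$, which is disjoint from $-\mathcal V$. Choose orthonormal vectors $\mathbf e,\mathbf e'$ such that the sets $\mathbf e\cdot\mathcal V$ and $-\mathbf e\cdot\mathcal V$ are disjoint. Consider the potentials
$$V=\chi_0(x)\,w\big(\mathbf e'\cdot(x-x_0)\big),\qquad w\in C^\infty(\mathbb R),\quad |w|\le1.$$

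*The data are uniformly smoothing.* Multiply $V$ by a fixed time cutoff equal to 1 on $[0,T]$. This does not change the data. Take cutoffs $\chi_1=1$ on the supports of all these potentials and $\chi_2=1$ on $\Omega$, with slightly larger supports contained in $\{-1<t<T+1\}$. Then
$$G_V-G_0=-G_0\chi_1Q\chi_1G_0,\qquad Q=V-VG_VV.$$

Let $D_t=-i\partial_t$ and $D_{\mathbf e}=-i\,\mathbf e\cdot\nabla$. These operators never differentiate $w$, and $[D,G_V]=-G_V(DV)G_V$ for each of them. So $Q$ and all its iterated commutators with them are bounded on $L^2$, uniformly in $w$.

It follows that $\|\Pi Q\Pi'\|\le C_N(1+r)^{-N}$ whenever $\Pi,\Pi'$ are joint spectral projections of $(D_t,D_{\mathbf e})$ onto unit squares at distance $r$. Put $\Lambda=(1+D_t^2+D_{\mathbf e}^2)^{1/2}$. Summing over squares shows that, for every $m$, the operators
$$\Lambda^{\pm m}Q\Lambda^{\mp m}\qquad\text{and}\qquad \Lambda^m\Pi_-Q\Pi_+\Lambda^m$$
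are uniformly bounded. Here $\Pi_\pm$ are the spectral projections onto any two fixed closed cones that meet only at 0.

Singularities of $G_0$ travel along null geodesics, and $\Lambda$ is elliptic on null covectors. By the choice of $\mathbf e$, if the supports are small enough there are two such cones with
$$\chi_1G_0\chi_2=\Pi_+\Lambda^mB_++R_+,\qquad \chi_1G_0^*\chi_2=\Pi_-\Lambda^mB_-+R_- .$$
Here $B_\pm:H^{-m}\to L^2$ and $R_\pm:H^{-m}\to H^m$ are bounded and independent of $w$.

Hence $\chi_2(G_V-G_0)\chi_2:H^{-m}\to H^m$ is bounded uniformly in $w$, for every $m$. The kernels of these operators therefore form a bounded set in $C^\infty$. Truncating their Fourier series shows that, for every $\epsilon>0$ and all small $\delta$, the data can be covered by $\exp(\delta^{-\epsilon})$ sets of diameter $\delta$.

*Counting.* Fix $m$ and a bump $w_0\in C_c^\infty((0,1);[0,1])$ with maximum 1. For a large fixed constant $c$, consider the $2^L$ profiles
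$$w(r)=L^{-m}\sum_{l=1}^L\iota_l\,w_0(cLr-l),\qquad \iota_l\in\{0,1\}.$$
For large $L$, the corresponding potentials have $C^{m-1}$ norm at most $1/m$. Their mutual sup distances equal $L^{-m}$. By the covering bound, two of them satisfy (2) with $\delta=L^{-m^2}$. These pairs, for $m=1,2,\dots$, form a compact family together with 0.

Suppose the conclusion of Corollary 2 held for this family with $k=1$ and some $\theta>0$. The transformation law for Christoffel symbols shows that the second derivatives of $\phi$ are $O(\delta^\theta)$. Since $\phi=\mathrm{id}$ near 0, we get $\phi=\mathrm{id}+O(\delta^\theta)$. Therefore
$$L^{-m}=\|V_1-V_2\|_\infty\le CL^{-\theta m^2},$$
which is false for large $m$. ∎
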